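\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pep}{P^{\mathrm{ep}}}
\newcommand{\Psite}{P^{\mathrm{site}}}
\newcommand{\HH}{\mathcal H}

\begin{document}

\begin{center}
\textbf{\large FOREST FIRES AND ECOLOGICAL SUCCESSIONS PERSIST \\ DOWN TO THE PERCOLATION THRESHOLD}
\footnote{\textit{AMS subject classification}. 60K35. \textit{Key words and phrases}. Forest fire model, SIRS epidemic, coexistence, percolation, cycle rank, configuration model.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
In the forest fire model of Durrett and Neuhauser, also called the SIRS epidemic, burnt trees regrow at rate $\beta$.
We prove that on $\Z^d$, $d \geq 2$, the fire has a nontrivial stationary distribution for every $\beta > 0$ as soon as its infection rate is at least the critical value of the model without regrowth.
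This condition is known to be necessary.
Its sufficiency was known in two dimensions only, and only strictly above the critical value.
We deduce coexistence in Lanchier's succession model in every dimension $d \geq 2$.
We also prove that on sparse random graphs the fire lasts for an exponentially long time, for every $\beta > 0$, whenever the reproduction number exceeds one.
All these results rest on an inequality, valid on arbitrary graphs, that bounds the probability of extinction in terms of the cycle rank of a percolation configuration.
\end{abstract}

\section{Introduction}

We consider the Markov process $\eta_t$ in which each site of a graph is in state 0, 1 or 2, and which evolves as follows.
\begin{enumerate}
\item A site in state 1 sends \emph{sparks} along each of its edges at rate $\lambda > 0$. A spark that lands on a 0 turns it into a 1. Other sparks have no effect.
\item A 1 becomes a 2 at rate one, and a 2 becomes a 0 at rate $\beta$.
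\item A site in state 2 turns each neighboring 0 into a 2 at rate $\mu$.
\end{enumerate}
On $\Z^d$ with nearest neighbor edges and $\beta = 1$, this is the succession model of Lanchier (2003), with birth rates $\lambda_1 = 2d\lambda$ and $\lambda_2 = 2d\mu$.
There 0 is a windfall, 1 a bracken and 2 a beech.
When $\mu = 0$ it is the forest fire model, or SIRS epidemic, of Durrett and Neuhauser (1991).
We use the language of fires and call the three states \emph{alive}, \emph{burning} and \emph{burnt}.
We say that \emph{coexistence} occurs on $\Z^d$ if there is a translation invariant stationary distribution under which there are a.s.\ infinitely many 1's and 2's.

When $\beta = \mu = 0$, the process reduces to a percolation model.
Give each site an exponential burning period with mean one, let it send sparks during this period, and declare the oriented edge $(x,y)$ open if $x$ sends at least one spark to $y$.
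We call this \emph{epidemic percolation} and denote its law by $\Pep_\lambda$.
An edge is open with probability $p = \lambda/(1+\lambda)$, and the sets of open edges leaving different sites are independent.
On $\Z^d$, $d \geq 2$, the critical value $\lambda_c$ for the existence of an infinite open path from the origin belongs to $(0,\infty)$; see Kuulasmaa (1982).

The basic question is whether a fire that can cross a virgin forest once can also maintain itself there, however slow the regrowth.
The process is not monotone, and the danger is that the fire travels to infinity and leaves nothing burning behind it.
Durrett and Neuhauser (1991) proved coexistence for $d = 2$, $\lambda > \lambda_c$ and all $\beta > 0$.
Andjel and Schinazi (1996) obtained coexistence in every dimension when regrowth is fast.
See Heeszel and Wascher (2026) and Mountford et al.\ (2026) for recent survival criteria.
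In the other direction, van den Berg, Grimmett and Schinazi (1998) proved that if $\lambda < \lambda_c$, coexistence is impossible for small $\beta$.
To our knowledge, the case of slow regrowth has remained open for $\lambda > \lambda_c$ when $d \geq 3$, and for $\lambda = \lambda_c$ in all dimensions $d \geq 2$.

\begin{theor}
\label{lattice}
Let $d \geq 2$, $\mu = 0$ and $\beta > 0$. There is $\varepsilon = \varepsilon(d,\beta) > 0$ such that, for all $\lambda > \lambda_c - \varepsilon$,
\begin{enumerate}
\item[a.] coexistence occurs;
\item[b.] from any configuration with a burning site, the fire survives forever with positive probability, and a.s.\ on this event every site burns at arbitrarily large times.
\end{enumerate}
\end{theor}

Together with the result of van den Berg, Grimmett and Schinazi, this gives for $d \geq 2$
$$ \textrm{coexistence occurs for every } \beta > 0 \quad \Longleftrightarrow \quad \lambda \geq \lambda_c. $$
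Lanchier (2003) deduced from the theorem of Durrett and Neuhauser that brackens and beeches can coexist in $d = 2$, and conjectured that the restriction on the dimension is unnecessary.
Our second theorem confirms this for all $d \geq 2$.

\begin{theor}
\label{succession}
Let $d \geq 2$, $\beta > 0$ and $\lambda > \lambda_c - \varepsilon(d,\beta)$. Then coexistence occurs for all parameters $(\lambda',\beta',\mu)$ with $\mu \geq 0$ in a neighborhood of $(\lambda,\beta,0)$.
\end{theor}

On a finite graph the fire eventually goes out, and the question is how long this takes.
Friedrich et al.\ (2024) proved exponential survival on expanders of large degree.
For the sparse configuration model, Lam and Nguyen (2026) proved it when both $\lambda$ and $\beta$ are large enough, and for all rates when the degrees have a very heavy tail.
He, Dhara and Mukherjee (2026) obtained stretched exponential survival for power law degrees.
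We show that the percolation condition is again sufficient.

\begin{theor}
\label{network}
Let $G_n$ be the configuration model on $n$ sites. Suppose that the empirical degree distribution converges to the law of a random variable $D$, and that the mean degree converges to $\E D \in (0,\infty)$. Let $\mu = 0$ and suppose that
$$ R_0 \ = \ \frac{\lambda}{1+\lambda} \ \frac{\E\, D(D-1)}{\E D} \ \in \ (1,\infty]. $$
Then for every $\beta > 0$ there is $c > 0$ such that, with probability tending to one, the fire started with all sites burning is still alive at time $e^{cn}$.
\end{theor}

The same holds for random regular graphs and for Erd\H{o}s--R\'enyi graphs with constant mean degree.
For regular graphs the threshold $R_0 = 1$ cannot be lowered; see Sect.~\ref{sec-network}.

The common source of these theorems is a general inequality.
In an oriented graph, call a set of sites \emph{strongly connected} if each of its sites can be reached from each other one by a path inside the set.
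Define the integer $r(A) \geq 0$ recursively: $r(A) \geq j+1$ if and only if $A$ contains a strongly connected set $K$, with at least two sites, such that $r(K \setminus \{v\}) \geq j$ for all $v \in K$.
This is the \emph{cycle rank} of Eggan (1963).
It is increasing in the sets of sites and edges, and deleting a site lowers it by at most one.
We write $\Psite_p$ for site percolation, in which each site independently has all its outgoing edges open with probability $p$, and all closed otherwise.

\begin{theor}
\label{general}
Let $\mu = 0$, $\beta > 0$ and $\Delta \geq 1$. There are $\lambda^+ > \lambda$ and $c, C > 0$, depending only on $\lambda$, $\beta$ and $\Delta$, with the following property. Let $\Lambda$ be a set of sites of a finite graph such that the sites of $\Lambda$ and their neighbors have degree at most $\Delta$. If all of $\Lambda$ is burning at time 0, then for all $t, \kappa \geq 0$,
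$$ P(\textrm{the fire is out at time } t) \cdot \max \Big\{ \Pep_{\lambda^+}(r(\Lambda) \geq \kappa), \, \Psite_p(r(\Lambda) \geq \kappa) \Big\} \ \leq \ C \,|\Lambda| \,(1+t) \,e^{-c\kappa}. $$
\end{theor}

The idea is that an observer who sees only the sparks cannot tell whether a tree that has stopped sending them is burnt or still smouldering.
If the fire goes out, a large cycle rank provides a site $o$ and many moments at which a smouldering tree would have sent the fire to $o$ along a path of living trees.
Each of these attempts has a fixed chance of success, and the rest of the fire cannot spoil it, so it is unlikely that they all fail.
We do not address the uniqueness of the stationary distribution, nor the case $d = 1$, where $\lambda_c = \infty$.

Sect.~\ref{sec-fuses} constructs the paths just mentioned, which we call fuses.
Theorem~\ref{general} is proved in Sect.~\ref{sec-general}.
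Theorems~\ref{lattice} and~\ref{succession} follow from the percolation estimates of Sect.~\ref{sec-perco} and the block construction of Sect.~\ref{sec-block}.
Theorem~\ref{network} is proved in Sect.~\ref{sec-network}.
Throughout, $c$ and $C$ are positive constants whose values may change from line to line.

\section{Construction and properties of the fuses}
\label{sec-fuses}

In this section and the next, $\mu = 0$, the graph is finite, $\Lambda$ satisfies the degree condition of Theorem~\ref{general}, and the initial configuration is deterministic but arbitrary.
Constants depend only on $\lambda$, $\beta$ and $\Delta$.
Multiple edges are allowed, each carrying its own sparks, and loops are ignored.

A \emph{script} at $x$ consists of an exponential burning period with rate one, a subsequent exponential burnt period with rate $\beta$, and, for each edge at $x$, a rate $\lambda$ Poisson process of sparks during the burning period.
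Each site receives an independent sequence of independent scripts.
Whenever it catches fire, including at time 0 if it is initially burning, it plays its first unused script.
An initially burnt site regrows after an independent exponential time.
This constructs the process.
Given the past up to a fixed time, the unused scripts and the remainders of the scripts of the burning sites are independent, and distributed as new scripts.

A \emph{signal} from $z$ is a spark sent by $z$.
In addition, each initially burning site sends a formal signal at time 0.
Signals are ordered by time, with ties at time 0 broken by a fixed order of the sites.
A signal from $z$ \emph{disturbs} $z$ and all its neighbors.
Let $\HH_t$ be the $\sigma$-field generated by the times, senders and targets of the sparks up to time $t$.
It does not record whether a spark had any effect.

Let $M \geq 3$ be a constant, to be fixed in Lemma~\ref{coupling}.
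For a given $t \geq 2M$, let $\tau(x)$ be the last time in $[0,t]$ at which $x$ is disturbed, with $\tau(x) = 0$ if there is none.
We call $x$ \emph{quiet} at time $t$ if $\tau(x) \leq t - 2M$, and \emph{dry} if it is quiet and alive throughout $[\tau(x)+M, t]$.

\begin{lemma}
\label{hidden}
Given $\HH_t$, the trajectories of the different sites on $[0,t]$ are independent. Moreover, for a site $x$ of degree at most $\Delta$:
\begin{enumerate}
\item[a.] if $x$ is quiet, then $P(x \textrm{ is dry} \mid \HH_t) \geq 1 - \varepsilon_M$, where the constant $\varepsilon_M$ tends to 0 as $M \to \infty$;
\item[b.] if $x$ sent a signal in $(t-2M,t]$, then $P(\eta_t(x) = 1 \mid \HH_t) \geq e^{-2(1+\lambda\Delta)M}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rates at which $x$ sends sparks, stops burning and regrows depend only on the state of $x$.
The joint density of the sparks and the trajectories is therefore a product over the sites, where the factor of $x$ involves only the trajectory of $x$ and the sparks that leave or reach $x$.
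This gives the independence.
It also identifies the conditional law at $x$.
Run the chain $1 \to 2 \to 0$, reignited by the given incoming sparks; require it to be burning when $x$ sends a spark; weight it by
$$ \exp \,(-\lambda \deg(x) \times \textrm{time spent burning}) \ \leq \ 1; $$
and normalize.

For a, condition also on the state at time $\tau(x)$.
No spark leaves or reaches $x$ in $(\tau(x),t]$, so the mean weight on this interval is at least $1/(1+\lambda\Delta)$.
We can thus take for $\varepsilon_M$ the probability that the two periods of a script add up to more than $M$, multiplied by $1+\lambda\Delta$.

For b, the site is burning at the time of its last signal.
The continuation that keeps burning until $t$ has weighted probability at least $e^{-2(1+\lambda\Delta)M}$, while all continuations together have weighted probability at most one.
\end{proof}

A script is \emph{short} if its burning period is at most $M$.
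It \emph{doubles} a neighbor $y$ if it contains two sparks to $y$ at least one unit of time apart.
Let $x$ be alive at time $s$, and let $\sigma$ and $\sigma'$ be its first two unused scripts.
We call $x$ a \emph{relay} if $\sigma$ contains no spark and its two periods add up to less than one, while $\sigma'$ is short and doubles every neighbor.
The \emph{charge} of $x$ is $\sigma'$ if $x$ is a relay, and $\sigma$ otherwise.

A \emph{fuse} at time $s$ is a self-avoiding path $x_0, \ldots, x_m$ in $\Lambda$, with $m \geq 0$, such that for each $i < m$,
\begin{enumerate}
\item[(1)] $x_i$ is alive at time $s$, and its charge is short and contains a spark to $x_{i+1}$;
\item[(2)] if $i+1 < m$ and $x_{i+1}$ is a relay, the charge of $x_i$ doubles $x_{i+1}$.
\end{enumerate}
The charges of $x_0, \ldots, x_{m-1}$ are called the charges of the fuse.
For $i < m$, we say that $x_i$ is \emph{lit} when it starts its charge.
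The final site $x_m$ is lit when a spark first lands on it after time $s$.

\begin{lemma}
\label{burn}
Consider a fuse at time $s$. If two sparks at least one unit of time apart land on $x_0$ during $(s,u]$, then $x_0$ is lit by time $u$. If $i < m$ and $x_i$ is lit by time $u$, then $x_{i+1}$ is lit by time $u+M$.
\end{lemma}

\begin{proof}
The final site, and any other site that is not a relay, is lit by the first spark that reaches it after time $s$.
A relay is alive again less than one unit of time after this first spark.
So it is lit at the latest by the second of any two sparks that reach it after time $s$ and are at least one unit apart.
Both claims follow, because a script that has started is played to its end whatever happens elsewhere.
\end{proof}

The next lemma compares fuses with percolation.
The relays act as an enhancement, in the spirit of Aizenman and Grimmett (1991), and produce the strict gain $\lambda^+ > \lambda$.

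\begin{lemma}
\label{coupling}
One can choose $M$, and $\lambda^+ > \lambda$ depending continuously on $\lambda$, so that the following holds for all $t \geq 2M$. On an enlarged probability space, there is an epidemic percolation $\omega$ on $\Lambda$ with parameter $\lambda^+$, independent of $\HH_t$, such that every self-avoiding $\omega$-open path of quiet sites is a fuse at time $t$ whose non-final sites are dry.
\end{lemma}

\begin{proof}
There are $c_1, c_2 > 0$, continuous in $\lambda$ and independent of $M \geq 3$, with two properties.
First, for each nonempty set $O$ of neighbors, a script has probability at least $c_1$ of burning for at most three units of time, having target set $O$, and doubling every site of $O$.
Second, a pair of scripts makes a relay with probability at least $c_2$.
Put $\gamma = (c_2/2)(c_1/\Delta)^\Delta$, choose $M$ so that $\varepsilon_M + e^{-M} \leq \gamma/2$, and let
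$$ \lambda^+ \ = \ \lambda + \gamma/(2\Delta). $$

We work conditionally on $\HH_t$.
For the construction only, treat each site of $\Lambda$ that is not quiet as dry, and give it independent dummy scripts.
For $x \in \Lambda$, let $\sigma_x$ be its first unused script.
Let $O_x$ be the target set of $\sigma_x$ if $x$ is dry and $\sigma_x$ is short, and $O_x = \varnothing$ otherwise.
Let $\rho_x$ be the indicator that $x$ is a dry relay.
Note that $\rho_x = 1$ implies $O_x = \varnothing$.

Given $(O_x,\rho_x)$, the script $\sigma_x$ doubles every site of $O_x$ with probability at least $c_1$.
On the other hand, among at most $\Delta$ Bernoulli variables with parameter $c_1/\Delta$, a success occurs with probability at most $c_1$.
We can therefore construct independent such variables $\xi_{x,y}$, indexed by the neighbors $y$ of $x$ and independent of $(O_x,\rho_x)$, so that
$$ \xi_{x,y} = 1 \ \textrm{ and } \ y \in O_x \quad \Longrightarrow \quad \sigma_x \textrm{ doubles } y. $$
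By Lemma~\ref{hidden}, this can be done independently for the different sites $x$.

Call $y$ \emph{boosted} if $\rho_y = 1$ and $\xi_{x,y} = 1$ for all neighbors $x \in \Lambda$ of $y$.
Let $O_y^*$ be the set of all neighbors of $y$ if $y$ is boosted, and $O_y^* = O_y$ otherwise.
These sets are independent, being functions of disjoint groups of independent variables.
Let $\nu_\lambda$ be the law of the target set of a script at $y$, and let $U$ be a nonempty increasing family of sets of neighbors with $\varnothing \notin U$.
A site is boosted with probability at least $\gamma$, and boosting replaces the empty set by the full set.
Hence
$$ P(O_y^* \in U \mid \HH_t) \ \geq \ \nu_\lambda(U) - \varepsilon_M - e^{-M} + \gamma \ \geq \ \nu_\lambda(U) + \Delta(\lambda^+ - \lambda) \ \geq \ \nu_{\lambda^+}(U). $$
The last inequality holds because raising the rate to $\lambda^+$ adds on average at most $\Delta(\lambda^+-\lambda)$ sparks.
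By Strassen's theorem, applied site by site, there is $\omega$ with conditional law $\Pep_{\lambda^+}$ whose open edges $(x,y)$ all satisfy $y \in O_x^*$.

Consider a self-avoiding $\omega$-open path of quiet sites.
Its non-final sites have $O^* \neq \varnothing$, so they are dry, and those that are relays are boosted.
Let $(x,y)$ be a step of the path.
If $x$ is a relay, its charge is short and doubles $y$.
Otherwise $y \in O_x$, so (1) holds.
If in addition $y$ is a non-final relay, then $y$ is boosted, so $\xi_{x,y} = 1$ and (2) holds.
\end{proof}

From now on $M$ and $\lambda^+$ are fixed.
As a first application, we show that the fire can spread from any recently disturbed site.

\begin{lemma}
\label{spread}
Let $t \geq 2M$ and $v, o \in \Lambda$. On the event that $v$ is not quiet at time $t$,
$$ P \big(\, o \textrm{ is disturbed during } (t-2M, \, t+|\Lambda|M+5] \ \big| \ \HH_t \big) \ \geq \ c \,\Pep_{\lambda^+}(v \to o \textrm{ in } \Lambda). $$
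\end{lemma}

\begin{proof}
We may assume that $o$ is quiet.
Let $G$ be the event that some fuse at time $t$ consists of quiet sites, ends at $o$, and starts at a neighbor $y$ of a site $x \in \Lambda$ that is not quiet.
Cutting an $\omega$-open path from $v$ to $o$ after its last non-quiet site gives
$P(G \mid \HH_t) \geq \Pep_{\lambda^+}(v \to o \textrm{ in } \Lambda)$.

Condition on $\HH_t$ and on the trajectories and unused scripts of the quiet sites.
These data determine $G$.
On $G$, use them to select $x$, the fuse, and a site $z$, equal or adjacent to $x$, that sent a signal in $(t-2M,t]$.
Since $z$ is not quiet, Lemma~\ref{hidden} shows that it is burning at time $t$ with conditional probability at least $c$.
Suppose that it is.

If $x$ is burning, the remainder of its script doubles $y$ by time $t+3$ with probability at least $c$.
If not, then with probability at least $c$ the following three events all occur: $z$ sends a spark to $x$ in $(t+1,t+2)$; $x$, if burnt, regrows before $t+1$; and the first unused script of $x$ doubles $y$ within its first three units of time.
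In both cases $y$ is lit by time $t+5$, and Lemma~\ref{burn} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{general}}
\label{sec-general}

For $t \geq 2M$, let $Q_t \in \HH_t$ be the event that every site of $\Lambda$ is disturbed during $[0,t]$ and is quiet at time $t$.
If $\Lambda$ is initially burning and the fire is out at time $t$, then $Q_{t+2M}$ occurs.
So Theorem~\ref{general} follows from the next proposition.

\begin{propo}
\label{persist}
For every initial configuration, every $t \geq 2M$ and every $\kappa \geq 0$,
$$ P(Q_t) \cdot \max \Big\{ \Pep_{\lambda^+}(r(\Lambda) \geq \kappa), \, \Psite_p(r(\Lambda) \geq \kappa) \Big\} \ \leq \ C \,|\Lambda| \,t \,e^{-c\kappa}. $$
\end{propo}

We first define the attempts to send the fire to a given site.
Fix $o \in \Lambda$ and an integer $a \geq 0$.
Let $e$ be a signal sent by $z$ at time $s$.
An \emph{$e$-fuse} is a fuse at time $s+M$ that starts at a neighbor of $z$, ends at $o$, avoids $z$, and avoids every site disturbed by a signal that comes after $e$ and is sent by time $s+M$.
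We call $e$ an \emph{attempt} if $s+M \geq a$, the site $z$ sends no spark in $(s,s+M]$, and an $e$-fuse exists.

The \emph{tail} of $e$ is the part of the script producing $e$ that comes after $e$.
A tail is an \emph{ember} if it contains no spark during its first $M$ units of time and doubles every neighbor during the next three.
At a site of degree at most $\Delta$, a new script has this form with probability at least some constant $\delta > 0$.

Let $e_1, e_2, \ldots$ be the successive attempts.
Denote by $E_k = E_k(o,a)$ the event that
\begin{enumerate}
\item[(i)] there are at least $k$ attempts;
\item[(ii)] the tails of $e_1, \ldots, e_{k-1}$ are not embers;
\item[(iii)] for all $i \leq j \leq k$, the script producing $e_j$ is not a charge of any $e_i$-fuse.
\end{enumerate}

\begin{lemma}
\label{attempts}
For all $k \geq 1$, we have $P(E_k) \leq (1-\delta)^{k-1}$.
\end{lemma}

\begin{proof}
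Give a signal the label $\ell = (z,j,m)$ if it is the $m$-th spark of the $j$-th script of $z$, with $m = 0$ for a formal signal.
Let $A_\ell$ be the event that $E_k$ occurs and $e_k$ has label $\ell$.
We claim that if, in a realization of $A_\ell$, we replace the tail of $e_k$ by any ember, we get another realization of $A_\ell$.

Let $s$ be the time of $e_k$.
In both realizations $z$ sends no spark in $(s,s+M]$.
Hence they have the same signals up to time $s+M$, the same trajectories up to time $s+M$ at all sites other than $z$, and the same trajectory at $z$ up to time $s$.
Let $e$ be a signal equal to or preceding $e_k$, sent at time $s'$.
We compare the $e$-fuses in the two realizations.

If $s'+M \geq s$, then $e$-fuses avoid $z$, either because $e = e_k$ or because $e_k$ disturbs $z$.
So they are the same in both realizations.

If $s'+M < s$, the two realizations differ at time $s'+M$ only in the content of the modified script.
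In neither realization is this script the first script of a relay, since it contains a spark or was started at time 0.
A fuse that does not have it as a charge is thus a fuse in both realizations.
Indeed, if $z$ is a non-final site of such a fuse, then either $z$ is a relay with two unmodified scripts, or its first unused script is unmodified and contains a spark.
In each case the charge of $z$, and whether $z$ is a relay, are the same in both realizations.
After the replacement the modified script is not short, so it is not a charge of any fuse.
Therefore no $e$-fuse is created.
If $e$ is an attempt, no $e$-fuse is destroyed either, by (iii).

It follows that the first $k$ attempts, their fuses and the charges of these fuses are unchanged, so (i) and (iii) still hold.
As for (ii), whether the tail of $e_i$ is an ember depends only on the sparks of its script up to $M+3$ units of time after $e_i$.
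If $i < k$ and this script is the modified one, then $e_i$ was sent before time $s-M$, because $e_i$ is an attempt.
The relevant sparks then occur before time $s+3 \leq s+M$, and they are unchanged.
This proves the claim.

Now suppose that the $j$-th script of $z$ has at least $m$ sparks, and condition on all the randomness except the part of this script that follows its $m$-th spark.
This part is distributed as a new script.
By the claim, the set of its values for which $A_\ell$ occurs is either empty or contains all the embers.
Hence
$$ P(A_\ell \textrm{ and the tail of } e_k \textrm{ is an ember}) \ \geq \ \delta \,P(A_\ell). $$
Summing over $\ell$ gives $P(E_{k+1}) \leq (1-\delta) P(E_k)$.
\end{proof}

Next, we find attempts by looking backwards from time $t$.
Call a signal \emph{terminal} if it is the last one sent by its sender in $[0,t]$.
For a terminal signal $e$ with sender $z$, let
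$$ V_e \ = \ \{\, x \in \Lambda \setminus \{z\} : \textrm{no signal after } e \textrm{ and up to time } t \textrm{ disturbs } x \,\}. $$
These sets are determined by $\HH_t$, and they increase with $e$.
For a set $\omega$ of open oriented edges in $\Lambda$, let $N_o(\omega)$ be the number of terminal signals $e$ such that $V_e$ contains an open path, possibly of length zero, from a neighbor of the sender of $e$ to $o$.

\begin{lemma}
\label{few}
For the configuration $\omega$ of Lemma~\ref{coupling}, all $o \in \Lambda$ and all $k \geq 1$,
$$ P(Q_t \textrm{ and } N_o(\omega) \geq k) \ \leq \ (t+2) \,(1-\delta)^{k-1}. $$
\end{lemma}

\begin{proof}
By Lemma~\ref{attempts}, it suffices to show that this event implies $E_k(o,a)$ for $a = \lceil \tau(o) \rceil$.

Let $e$ be a signal counted by $N_o(\omega)$, sent at time $s$.
It disturbs $\Lambda$, so $s \leq t-2M$.
The sites $x$ of $V_e$ satisfy $\tau(x) \leq s$, and in particular $s+M \geq a$.
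Take the corresponding open path to be self-avoiding.
It is a fuse at time $t$, and its non-final sites are dry, hence alive throughout $[s+M,t]$.
So it was already a fuse at time $s+M$, and $e$ is an attempt.
Thus (i) holds, and the first $k$ attempts are sent by time $t-2M$.

Consider an $e_i$-fuse with $i \leq k$, and suppose that one of its sites is lit by time $t$.
Lighting a site disturbs it, so on $Q_t$ this happens by time $t-2M$.
By Lemma~\ref{burn}, the next site is also lit by time $t$.
Continuing along the fuse, we find that a spark lands on $o$ during $(a,t]$, which contradicts $a \geq \tau(o)$.
Hence no site of these fuses is lit by time $t$.
This gives (iii).
It also gives (ii), since an ember would light the first site of the fuse by time $t-M+3 \leq t$.
\end{proof}

\begin{lemma}
\label{many}
Let $k \geq 1$. On $Q_t$, for any $\omega$ such that $r(\Lambda) \geq (\Delta+1)k+1$, there is $o \in \Lambda$ with $N_o(\omega) \geq k$.
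\end{lemma}

\begin{proof}
Let $A_0 = \Lambda$.
For $i = 1, \ldots, k$, choose a strongly connected set $K_i \subset A_{i-1}$ with $r(K_i) = r(A_{i-1})$.
Let $f_i$ be the last signal in $[0,t]$ that disturbs $K_i$, which exists on $Q_t$, and let $z_i$ be its sender.
Let $A_i$ be obtained from $K_i$ by deleting the sites disturbed by $f_i$.
Each step lowers the rank by at most $\Delta+1$, so $r(A_k) \geq 1$ and we can pick $o \in A_k$.

The signals $f_i$ are terminal, and they are distinct because $f_i$ does not disturb $A_i$.
Moreover $o \in K_i \setminus \{z_i\} \subset V_{f_i}$.
Take a self-avoiding open path in $K_i$ from a site disturbed by $f_i$ to $o$.
If it visits $z_i$, keep only the part after $z_i$.
The resulting path shows that $f_i$ is counted by $N_o(\omega)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{persist}]
We may assume that $k = \lfloor (\kappa-1)/(\Delta+1) \rfloor \geq 1$.
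Since $\omega$ is independent of $\HH_t$, the last two lemmas give
$$ P(Q_t) \,\Pep_{\lambda^+}(r(\Lambda) \geq \kappa) \ \leq \ \sum_{o \in \Lambda} P(Q_t \textrm{ and } N_o(\omega) \geq k) \ \leq \ |\Lambda| \,(t+2) \,(1-\delta)^{k-1}. $$
The same computation applies to a site percolation $\omega'$ independent of $\HH_t$, once we show that, for each fixed $o$ and given $\HH_t$, the variable $N_o(\omega')$ is stochastically smaller than $N_o(\omega)$.
This is a version of a comparison of Kuulasmaa (1982).

Go through the sets $V_e$ that contain $o$ in increasing order, and grow a set $A$, initially equal to $\{o\}$.
As long as the current $V_e$ contains an untested site $x \neq o$ adjacent to $A$, choose a neighbor $y \in A$ of $x$ and test whether $(x,y)$ is $\omega$-open.
No edge leaving $x$ has been examined before, so the test is positive with conditional probability at least $p$.
Thin this probability to exactly $p$ with an independent coin.
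On success, declare $x$ open in $\omega'$ and add it to $A$; otherwise declare it closed.
At the end, give independent states to the untested sites.
Then $\omega'$ has law $\Psite_p$.
After stage $e$, the set $A$ consists of the sites with an $\omega'$-open path to $o$ in $V_e$, and each of them also has an $\omega$-open path to $o$ in $V_e$.
Thus $N_o(\omega') \leq N_o(\omega)$.
\end{proof}

\section{Proof of Theorems \ref{lattice} and \ref{succession}: percolation estimates}
\label{sec-perco}

Let $\Lambda_L = [-L,L]^d \cap \Z^d$.
In this section $P$ denotes epidemic percolation on $\Z^d$ with a fixed parameter larger than $\lambda_c$.
The states of the edges are increasing functions of independent variables, so the Harris--FKG inequality holds.

\begin{propo}
\label{perco}
Let $d \geq 2$. For all large $L$ and all $x, y \in \Lambda_{3L}$,
$$ P \big( r(\Lambda_L) \geq c L^{2/3} \big) \ \geq \ c \qquad \textrm{and} \qquad P(x \to y \textrm{ in } \Lambda_{9L}) \ \geq \ \exp(-C L^{1/3}). $$
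\end{propo}

To bound the rank we use a variant of the brambles of Seymour and Thomas (1993).

\begin{lemma}
\label{bramble}
Suppose that $\Lambda$ contains a family of strongly connected sets, each with at least two sites, such that no site belongs to more than $m$ of them. Suppose that their intersection graph remains nonempty and connected whenever fewer than $q$ of the sets are removed. Then $r(\Lambda) \geq \lfloor q/m \rfloor$.
\end{lemma}

\begin{proof}
Let $j = \lfloor q/m \rfloor$, and let $U_X$ be the union of the sets of the family that avoid $X \subset \Lambda$.
If $|X| < j$, then $U_X$ is strongly connected and has at least two sites.
Since $U_X \setminus \{v\} \supset U_{X \cup \{v\}}$, downward induction on $|X|$ gives $r(U_X) \geq j - |X|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{perco} for $d \geq 3$]
We use Lemma 3.7(i) of Andjel, Chabot and Saada (2015): there are $\theta > 0$ and an integer $k \geq 1$ such that, for all $n \geq 1$,
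\begin{equation}
\label{shell}
P(x \to y \textrm{ in } \Lambda_{n+k} \setminus \Lambda_n) \ \geq \ \theta \qquad \textrm{for all } x, y \in \Lambda_{n+k} \setminus \Lambda_n.
\end{equation}
Any $x, y \in \Lambda_{3L}$ lie on the boundary of a common translate of $\Lambda_{3L}$ contained in $\Lambda_{9L}$.
To see this, shift the cube along the first axis until a face contains $x$, and along the second axis until a face contains $y$, each time in a direction that keeps the other point in the cube.
So the second estimate follows from \eqref{shell}.

Let $n = \lfloor L/3 \rfloor$ and $N = \lfloor n/k \rfloor$.
For $1 \leq i \leq N$, consider the shells
$$ S_i \ = \ \Lambda_{n+ik} \setminus \Lambda_{n+(i-1)k} \qquad \textrm{and} \qquad S_i' \ = \ S_i + (n,0,\ldots,0). $$
They lie in $\Lambda_L$, and each of the two families consists of disjoint sets.
The shell $S_i$ is connected and has points both inside and outside $S_j'$, so there is a site $w_{ij} \in S_i \cap S_j'$.
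Fix a site in each shell, and let $K_i$ (resp.\ $K_j'$) be its strongly connected component within $S_i$ (resp.\ $S_j'$).
By \eqref{shell} and the Harris--FKG inequality, $P(w_{ij} \in K_i \cap K_j') \geq \theta^4$.
Hence, with probability at least $\theta^4/2$, the intersection graph of these $2N$ sets has at least $\theta^4 N^2/2$ edges.

By a theorem of Mader (1972), a graph with average degree at least $4q$ has a $q$-connected subgraph.
We obtain such a subgraph with $q = \lfloor \theta^4 N/8 \rfloor$.
For large $L$, each of its sets meets two disjoint sets, and so has at least two sites.
Lemma~\ref{bramble} with $m = 2$ gives $r(\Lambda_L) \geq cL$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{perco} for $d = 2$]
Let $f(n)$ be the probability that $[0,2n] \times [0,n]$ contains no open path from its left side to its right side.
Cox and Durrett (1988, Sect.~2) proved that $f(n) \to 0$ above the critical value.
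We first recall the standard way to make this quantitative.

The rectangle $[0,jn] \times [0,n]$ is crossed from left to right if its $j-1$ successive $2n \times n$ subrectangles are, and if each square in which two of them overlap is crossed both upwards and downwards.
Indeed, two horizontal crossings of such a square either meet or lie one above the other, and in the second case one of the two vertical crossings leads from the first to the second.
So the crossing fails with probability at most $3j f(n)$.
Using two disjoint strips, we get $f(3n) \leq (18 f(n))^2$.
Hence, for a suitable $n_0$, we have $f(w) \leq \exp(-c\sqrt w)$ for all $w$ of the form $3^m n_0$.
Choose such a $w$ in $[L^{1/3}, 3L^{1/3})$.
With probability tending to one, every rectangle in $\Lambda_{9L}$ whose shorter side has length $w$ is crossed lengthwise in both directions.

Let $x, y \in \Lambda_{3L}$ be on the same row or column, and take such a rectangle containing both.
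If the two transversal segments through $x$ and $y$ are open in both directions, then $x \to y$.
By the Harris--FKG inequality, this has probability at least $e^{-Cw}$.
Combining a row and a column proves the second estimate.

Let $n = \lfloor L/2 \rfloor$ and $N = \lfloor n/(3w) \rfloor$, and consider in $\Lambda_L$ the annuli
$$ A_i \ = \ (3iw,3iw) + \{\, x : n-w \leq |x|_\infty \leq n \,\}, \qquad 1 \leq i \leq N. $$
The clockwise crossings of the four sides of $A_i$ meet in the corner squares, and so contain an oriented circuit $K_i$ around the annulus.
For $i < j$, the right side of $A_i$ and the bottom side of $A_j$ cross away from the corner squares, so $K_i$ meets $K_j$.
A site belongs to at most four annuli.
Lemma~\ref{bramble} with $q = N$ and $m = 4$ gives $r(\Lambda_L) \geq cL^{2/3}$.
\end{proof}

\section{Proof of Theorems \ref{lattice} and \ref{succession}: block construction}
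\label{sec-block}

Fix $d \geq 2$ and $\beta > 0$, and take $\Delta = 2d$.
Since $\lambda^+$ is continuous in $\lambda$ and larger than $\lambda$, there is $\varepsilon \in (0,\lambda_c)$ such that $\lambda^+ > \lambda_c$ for all $\lambda > \lambda_c - \varepsilon$.
Fix such a $\lambda$.
Say that a set is \emph{swept} during a time interval if each of its sites is disturbed during this interval.
Let $T = T_L = \exp(\sqrt L)$ and
$$ F_L \ = \ \{\, \Lambda_L \textrm{ is swept during } [0,T], \textrm{ but } \Lambda_{3L} \textrm{ is not swept during } (T,2T] \,\}. $$

\begin{lemma}
\label{block}
Let $\mu = 0$. For large $L$, for the process restricted to any cube $\Lambda_R$ with $R > 9L$, and for any initial configuration, $P(F_L) \leq \exp(-cL^{2/3})$.
\end{lemma}

\begin{proof}
Let $S = (|\Lambda_{9L}|+2)M+5$, $J = \lfloor T/S \rfloor - 1$ and $t_j = T + jS$.
Define $Q_t$ with $\Lambda = \Lambda_L$.
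By Propositions~\ref{persist} and~\ref{perco},
$$ P(Q_{t_1} \cup \cdots \cup Q_{t_J}) \ \leq \ C L^d \,T^2 \exp(-cL^{2/3}). $$
For $o \in \Lambda_{3L}$, let $B_j(o) \in \HH_{t_j}$ be the event that $o$ is not disturbed during $(T,t_j]$ and that $\Lambda_L$ contains a non-quiet site at each of the times $t_1, \ldots, t_j$.
Lemma~\ref{spread} with $\Lambda = \Lambda_{9L}$ and Proposition~\ref{perco} give
$$ P(B_{j+1}(o)) \ \leq \ \big( 1 - c \exp(-CL^{1/3}) \big) \,P(B_j(o)). $$
Since $J \geq \exp(\sqrt L/2)$ for large $L$, we get $P(B_J(o)) \leq e^{-L}$.
Finally, if $F_L$ occurs but none of the $Q_{t_j}$ does, then $B_J(o)$ occurs for some $o \in \Lambda_{3L}$.
\end{proof}

We now construct the process on $\Z^d$ from the usual graphical representation, with Poisson arrows for rules 1 and 3 and Poisson marks for rule 2.
Sparks are the arrows of rule 1 that leave a burning site.
Let $R = \lceil AT \rceil$ for a large constant $A$.
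The process and its restriction to $\Lambda_R$ agree on $\Lambda_{3L+1}$ up to time $2T$, unless a chronological path of arrows leads from outside $\Lambda_R$ to $\Lambda_{3L+1}$ by that time.
Such a path has at least $m = \lceil R/2 \rceil$ arrows.
When $\mu = 0$, its probability is thus at most
$$ |\Lambda_{3L+1}| \,(4d\lambda T)^m / m! \ \leq \ e^{-T}. $$
Let $F_L^*$ be the event that such a path exists or that $F_L$ occurs for the restricted process.
It contains the event $F_L$ for the process on $\Z^d$.
It depends only on the initial configuration and on the graphical representation in $\Lambda_{R+1} \times (0,2T]$.
For large $L$, uniformly in the initial configuration,
\begin{equation}
\label{local}
P(F_L^*) \ \leq \ \exp(-cL^{2/3}).
\end{equation}

\begin{proof}[Proof of Theorems~\ref{lattice}.a and~\ref{succession}]
Let $\alpha = 6^{-324}$.
Since $R^2 = O(\exp(2\sqrt L))$, by \eqref{local} we can fix $L$ so that $3R^2 P(F_L^*) \leq \alpha/2$ for all initial configurations.
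We then perturb the rates as in Lanchier (2003), who credits this idea to Schinazi.
If $(\lambda',\beta',\mu)$ is close enough to $(\lambda,\beta,0)$, the two graphical representations can be coupled to agree in $\Lambda_{R+1} \times (0,2T]$ with probability arbitrarily close to one.
So $3R^2 P(F_L^*) \leq \alpha$ for all such parameters, and we work with any of them.

Start with all sites burning.
Call $(i,n)$ \emph{wet} if $(iL,0,\ldots,0) + \Lambda_L$ is swept during $(nT,(n+1)T]$, or during $[0,T]$ when $n = 0$.
All the points $(i,0)$ are wet.
Let $F_{i,n}$ be the event $F_L^*$ translated by $(iL,0,\ldots,0)$, for the process restarted at time $nT$.
If $(i,n)$ is wet and $F_{i,n}$ does not occur, then $(i-1,n+1)$, $(i,n+1)$ and $(i+1,n+1)$ are wet.

The range of dependence of these events grows with $L$, so we group them.
For $a+b$ even and $b \geq 0$, declare $(a,b)$ open if no $F_{i,n}$ occurs with
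$$ |i - aR| \leq R \qquad \textrm{and} \qquad bR \leq n < (b+1)R. $$
There are at most $3R^2$ such pairs $(i,n)$.
If $(aR,bR)$ is wet and $(a,b)$ is open, then both points $((a \pm 1)R,(b+1)R)$ are wet.
Points $(a,b)$ at sup-distance larger than 4 involve disjoint space-time regions.
Among events $F_{i,n}$ with disjoint regions, take one with the largest $n$, and condition on the graphical representation outside its region.
This determines its initial configuration and all the other events.
By induction and a union bound, any $k$ points at mutual distances larger than 4 are all closed with probability at most $\alpha^k$.

This is 4-dependent oriented percolation with density at least $1-\alpha$, in the sense of Durrett (1995, Sect.~4).
By Theorem 4.2 there, the probability that $(0,b)$ can be reached from level 0 has lower limit at least $19/20$ along even $b$.
Hence, for all large even $b$, a spark leaves $\Lambda_{L+1}$ during $(bRT,(bR+1)T]$ with probability at least $1/2$.
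By translation invariance,
$$ 2d\lambda' \,|\Lambda_{L+1}| \int_{bRT}^{(bR+1)T} P(\eta_t(0) = 1) \,dt \ \geq \ \frac12. $$
The process is Feller, so a limit point of the Ces\`aro averages of its law is a translation invariant stationary distribution.
By the last display it has a positive density of 1's.
The set of configurations without 1's is absorbing, so conditioning on its complement preserves stationarity.
The conditioned measure is translation invariant, and therefore has a.s.\ infinitely many 1's.
One unit of time later, infinitely many of these sites are in state 2, so by stationarity it also has a.s.\ infinitely many 2's.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattice}.b]
Let $L_k = 3^k L$, with $L$ so large that $2T_{L_k} \leq T_{L_{k+1}}$ for all $k \geq 0$ and that the bounds \eqref{local} at the scales $L_k$ add up to at most $1/2$.
Suppose that $\Lambda_L$ is initially burning and that no $F_{L_k}$ occurs.
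By induction, $\Lambda_{L_{k+1}}$ is swept during $(T_{L_k},2T_{L_k}]$ for every $k$, so every site is disturbed at arbitrarily large times.
When a site is disturbed, it has conditional probability at least $c$ of being on fire one unit of time later.
By the conditional Borel--Cantelli lemma, the event $\Omega$ that every site burns at arbitrarily large times has probability at least $1/2$.

From any configuration with a burning site $x$, the cube $x + \Lambda_L$ is entirely burning at time 1 with probability at least some $c' > 0$.
So $P(\Omega) \geq c'/2$ from every such configuration.
By the Markov property and L\'evy's zero-one law, $\Omega$ occurs a.s.\ on the event of survival.
\end{proof}

\section{Proof of Theorem \ref{network}}
\label{sec-network}

By Theorem~\ref{general}, it suffices to find a constant $\Delta$ and a set $\Lambda$, determined by $G_n$ and satisfying the degree condition, such that site percolation with parameter $p$ gives $r(\Lambda) \geq cn$ with high probability.
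Indeed, with high probability $G_n$ is then a graph on which $\Psite_p(r(\Lambda) \geq cn) \geq 1/2$.
As in Krivelevich (2018), we use the fact that the percolated graph is denser globally than locally.

Since $R_0 > 1$, Theorem 3.5 of Janson (2009a) applies.
It states that the numbers of sites and edges of the largest open cluster, divided by $n$, converge in probability to
$$ p \,\E \big( 1 - (1-u)^D \big) \qquad \textrm{and} \qquad (pu - u^2/2) \,\E D, $$
where $u \in (0,1)$ solves $p \,\E [ D (1 - (1-u)^{D-1}) ] = u \,\E D$.
Let $X$ be binomial with parameters $D$ and $u$.
The two limits equal $p \,P(X \geq 1)$ and $p \,\E X - (p/2) \,\E(X ; X \geq 2)$.
The second exceeds the first by $(p/2) \,\E (X-2)^+$, which is positive because $R_0 > 1$ forces $P(D \geq 3) > 0$.

Let $\Lambda$ be the set of sites that have, together with all their neighbors, degree at most $\Delta$.
Our assumptions make the degrees uniformly integrable.
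So the size of the complement of $\Lambda$, and then the number of edges that touch it, are arbitrarily small fractions of $n$ when $\Delta$ is large.
We can thus fix $\Delta$ and $\zeta \in (0,1)$ such that, with high probability, the part $H$ of the largest cluster that lies in $\Lambda$ has
$$ e(H) \ \geq \ v(H) + 2\zeta n, $$
where $e$ and $v$ count edges and sites.

Next, let $\alpha > 0$ be small and $1 \leq s \leq \alpha n$.
If $s$ sites of degree at most $\Delta$ span more than $(1+\zeta)s$ edges, then $\lfloor (1+\zeta)s \rfloor + 1$ of their half-edges, belonging to distinct edges, are matched within the set.
The probability that such a set exists is at most
$$ (en/s)^s \ 2^{\Delta s} \ (Cs/n)^{(1+\zeta)s} \ \leq \ \big( C' (s/n)^{\zeta} \big)^s. $$
For small $\alpha$, the sum over $s \leq \alpha n$ tends to 0, so we may assume that there is no such set.

Let $\kappa = r(H) \leq r(\Lambda)$.
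The edges of $H$ are open in both directions.
By the definition of the rank, every connected subgraph with at least two sites contains a site whose deletion lowers its rank.
Delete such a site from each component with more than $\alpha n$ sites, and repeat.
After $\kappa$ rounds no such component remains, and at most $\kappa/\alpha$ sites have been deleted.
Hence
$$ v(H) + 2\zeta n \ \leq \ e(H) \ \leq \ \Delta\kappa/\alpha + (1+\zeta) \,v(H). $$
This gives $\kappa \geq \alpha\zeta n/\Delta$ and completes the proof of Theorem~\ref{network}. \qed

\medskip
When the sum of the squared degrees is $O(n)$, the graph $G_n$ is simple with probability bounded away from 0; see Janson (2009b).
So the theorem extends to random regular graphs and, by conditioning on the degrees, to Erd\H{o}s--R\'enyi graphs.

Finally, consider a simple $\Delta$-regular graph with $R_0 = (\Delta-1)p < 1$.
During one burning period, a site can ignite the site that ignited it, or ignite another neighbor more than once, only by using a regrowth that occurs during this period.
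Each ignition therefore causes on average at most $R_0 + \Delta\beta$ others.
For $\beta < (1-R_0)/\Delta$, the expected total number of ignitions, and hence the expected duration of the fire, is $O(n)$.
The threshold in Theorem~\ref{network} is thus sharp for regular graphs.

\section*{References}
\begin{list}{}{\setlength{\leftmargin}{14pt}\setlength{\itemindent}{-14pt}\setlength{\itemsep}{0pt}\small}
\item \textsc{Aizenman, M. and Grimmett, G.} (1991). Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Statist. Phys.} \textbf{63}, 817--835.
\item \textsc{Andjel, E., Chabot, N. and Saada, E.} (2015). A shape theorem for an epidemic model in dimension $d \geq 3$. \emph{ALEA} \textbf{12}, 917--953.
\item \textsc{Andjel, E. and Schinazi, R.} (1996). A complete convergence theorem for an epidemic model. \emph{J. Appl. Probab.} \textbf{33}, 741--748.
\item \textsc{van den Berg, J., Grimmett, G. and Schinazi, R.} (1998). Dependent random graphs and spatial epidemics. \emph{Ann. Appl. Probab.} \textbf{8}, 317--336.
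\item \textsc{Cox, J. T. and Durrett, R.} (1988). Limit theorems for the spread of epidemics and forest fires. \emph{Stochastic Process. Appl.} \textbf{30}, 171--191.
\item \textsc{Durrett, R.} (1995). Ten lectures on particle systems. \emph{Lecture Notes in Math.} \textbf{1608}, 97--201. Springer.
\item \textsc{Durrett, R. and Neuhauser, C.} (1991). Epidemics with recovery in $D = 2$. \emph{Ann. Appl. Probab.} \textbf{1}, 189--206.
\item \textsc{Eggan, L. C.} (1963). Transition graphs and the star-height of regular events. \emph{Michigan Math. J.} \textbf{10}, 385--397.
\item \textsc{Friedrich, T., G\"obel, A., Klodt, N., Krejca, M. and Pappik, M.} (2024). Analysis of the survival time of the SIRS process via expansion. \emph{Electron. J. Probab.} \textbf{29}.
\item \textsc{He, Z., Dhara, S. and Mukherjee, D.} (2026). Waning immunity fails to restore a positive epidemic threshold on power-law networks. arXiv:2604.24684.
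\item \textsc{Heeszel, A. and Wascher, M.} (2026). Epidemics with avoidance and isolation on $\Z^d$. arXiv:2609.03359.
\item \textsc{Janson, S.} (2009a). On percolation in random graphs with given vertex degrees. \emph{Electron. J. Probab.} \textbf{14}, 86--118.
\item \textsc{Janson, S.} (2009b). The probability that a random multigraph is simple. \emph{Combin. Probab. Comput.} \textbf{18}, 205--225.
\item \textsc{Krivelevich, M.} (2018). Finding and using expanders in locally sparse graphs. \emph{SIAM J. Discrete Math.} \textbf{32}, 611--623.
\item \textsc{Kuulasmaa, K.} (1982). The spatial general epidemic and locally dependent random graphs. \emph{J. Appl. Probab.} \textbf{19}, 745--758.
\item \textsc{Lam, P. and Nguyen, O.} (2026). Supercriticality of the SIRS on random networks. arXiv:2604.28150.
\item \textsc{Lanchier, N.} (2003). Ecological succession model. Preprint, arXiv.
\item \textsc{Mader, W.} (1972). Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte. \emph{Abh. Math. Sem. Univ. Hamburg} \textbf{37}, 86--97.
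\item \textsc{Mountford, T., Santos, R., Terra, C. and Vares, M. E.} (2026). The contact process with temporary immunity on $\Z$. arXiv:2611.19114.
\item \textsc{Seymour, P. and Thomas, R.} (1993). Graph searching and a min-max theorem for tree-width. \emph{J. Combin. Theory Ser. B} \textbf{58}, 22--33.
\end{list}

\end{document}
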